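\documentclass[10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage,hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{observation}[thm]{Observation}

\renewcommand{\theequation}{\Roman{equation}}

\newcommand\N{\mathbb{N}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\M{\mathbb{M}}
\newcommand\cR{\mathcal{R}}
\newcommand\cF{\mathcal{F}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fn{\mathfrak{n}}
\newcommand\fc{\mathfrak{c}}
\DeclareMathOperator\cl{cl}
\DeclareMathOperator\fr{fr}
\DeclareMathOperator\rk{rk}
\DeclareMathOperator\dist{dist}

\title{Polynomial Boundedness for Expansions by Restricted Exponential and Noetherian Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

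\begin{document}

\begin{abstract}
Let $\cR$ be any polynomially bounded o-minimal expansion of the real field. Its expansion by $\exp|_{[0,1]}$ is o-minimal by a theorem of Speissegger. We settle the question whether this expansion is again polynomially bounded: it is, and it has the same field of exponents as $\cR$. More generally, adjoining to $\cR$ restrictions to compact boxes of solutions of smooth definable systems $Df=G(u,f)$ preserves o-minimality, polynomial boundedness and the field of exponents, and the result is model complete relative to $\cR$. We take extensions apart one class at a time, and then count; the counting step is modeled on Gehret's proof of NIP for the asymptotic couple of logarithmic transseries. As consequences, $(\cR,x^r)$ is polynomially bounded for every real $r$, and Wilkie's model completeness theorem for $\exp$ holds over $\cR$.
\end{abstract}

\maketitle

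\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{introduction}

\noindent
An o-minimal expansion of the real field is polynomially bounded or else defines the exponential function~\cite{dichotomy}. Much of what is known about passing from the first kind of structure to the second carries a side condition: the polynomially bounded structure must already define $\exp|_{[0,1]}$. This is so in~\cite[Theorem B]{DS}, in~\cite{kaplan}, and in the recent paper~\cite{BCN}, while~\cite{linear} requires an arc of the sine function as well. The condition would be harmless if adjoining these functions always preserved polynomial boundedness and the field of exponents. To the best of our knowledge, whether it does has remained open. We prove that it does, for a much larger class of functions.

\medskip\noindent
Fix a polynomially bounded o-minimal expansion $\cR$ of the real field. Unless another structure is named, \emph{definable} means definable in $\cR$ with real parameters. The \textbf{field of exponents} of $\cR$ is the field $K$ of all $r\in\R$ for which $x\mapsto x^r$ is definable on $\R^{>0}$.

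\medskip\noindent
Call a $C^\infty$ map $f:U\to\R^q$, with $U\subseteq\R^p$ open, \textbf{Noetherian over $\cR$} if
\[
Df(u)=G\big(u,f(u)\big)\qquad(u\in U)
\]
for some definable $C^\infty$ matrix-valued map $G$ on a definable open set $V$ containing the graph of $f$. The restriction of $f$ to a compact box $B\subseteq U$ is a \textbf{restricted Noetherian map over $\cR$}. Polynomial $G$ give the classical Noetherian functions of Khovanskii and Tougeron, among them $\exp$, the pair $(\sin,\cos)$, and all Pfaffian chains. Taking $p=1$ gives the compact arcs of trajectories of smooth definable vector fields, in any dimension.

\medskip\noindent
Our main result, Theorem~\ref{main}, says that \emph{the expansion of $\cR$ by any family of restricted Noetherian maps over $\cR$ is o-minimal, is polynomially bounded with field of exponents $K$, and is model complete relative to $\cR$.}

\medskip\noindent
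If $\cR$ is the real field itself, these maps are analytic, and the theorem is contained in the work of Wilkie~\cite{wilkie} and Gabrielov~\cite{gabrielov}. In general one cannot simply adjoin all restricted analytic functions, since Le Gal~\cite{legal} has shown that this can destroy o-minimality. The closest results for arbitrary $\cR$ concern its Pfaffian closure, which is o-minimal~\cite{pfaffian} and exponentially bounded~\cite{LMS}. They bound the functions definable in $(\cR,\exp|_{[0,1]})$ only by iterated exponentials, and they do not apply to systems that are not Pfaffian.

\medskip\noindent
The counting step of the proof is modeled on an argument of Gehret~\cite{gehret}. He shows that a simple extension of a model of the theory of $(\Gamma_{\log},\psi)$ is built by a chain of steps, each adding one new class, namely a copy of $\Z$ in the $\Psi$-set, followed by at most one further generator. A bound on the length of the chain gives a cardinal bound on the number of types, and this forces the finitary property NIP. Our classes are the archimedean classes of the value group; for a Hardy field these correspond to the points of the $\Psi$-set. We remove them one at a time, bound the length of the resulting chain, deduce a cardinal bound, and obtain uniform finiteness from it. Our cardinal bound does not depend on the model, so saturation takes the place of Gehret's forcing and absoluteness argument.

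\medskip\noindent
In Section~\ref{approximate} we show that certain approximate solutions are close to exact ones. This is where the differential equation is used. The device of describing a frontier by means of Taylor polynomials is due to Gabrielov~\cite{gabrielov}.

\medskip\noindent
In Section~\ref{extensions} we prove Theorem~\ref{step}, which removes one class from the extension generated by a nonstandard point on the graph of $f$. The use of valuations in such problems goes back to~\cite{wilkie}, and a related lifting of points from a residue field, for restricted exponential polynomials, appears in~\cite{BG}. Section~\ref{examples} illustrates the theorem.

\medskip\noindent
In Section~\ref{counting} we carry out the count, and in Section~\ref{polybdd} we deduce the main result.

\medskip\noindent
Section~\ref{other} has applications to the unrestricted exponential, to power functions and to logarithmic spirals. Section~\ref{conclusion} records some questions.

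\subsection{O-minimality Conventions}
We use the basic theory in~\cite{tame,DM} freely. Cells are definable and of class $C^2$. We put $\fr X:=\cl X\setminus X$, write $|\cdot|$ for euclidean and operator norms, and let $\dim$ denote Hausdorff dimension, which is the usual dimension for definable sets and for $C^1$ manifolds. The letter $C$ stands for positive real constants, not always the same. For a bounded cell $X$ put
\[
\varphi_X(x):=\min\big(1/2,\ \dist(x,\fr X)\big)\qquad(x\in X),
\]
with $\varphi_X=1/2$ if $X$ is a point. This function is positive and $1$-Lipschitz. The sets $\{\varphi_X\geq t\}$, $t>0$, are compact, so polynomial boundedness gives:

\begin{fact}
\label{loj}
If $g$ is a continuous definable function on a bounded cell $X$, then $|g|\leq\varphi_X^{-l}$ for some $l\in\N$.
\end{fact}

\noindent
By~\cite{dichotomy}, every nonzero definable germ at $0^+$ is asymptotic to $ct^r$ for some $c\neq0$ and $r\in K$.

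\subsection{Model Theory Conventions}
Put $\fc:=2^{\aleph_0}$. Let $\M$ be a $(2^{\fc})^+$-saturated elementary extension of the expansion of $\R$ by \emph{all} relations and functions. A real set or function and its extension to $\M$ have the same name. For $A\subseteq\M$, let $\langle A\rangle$ be the field of all values of definable functions at tuples from $A$; it is an elementary extension of $\cR$. For $x\in\M^n$, let $\rk x$ be the least dimension of a definable set containing $x$. Two tuples \textbf{have the same type} if they lie in the same definable sets.

\medskip\noindent
Let $v$ be the valuation whose ring is the convex hull of $\R$. We need the valuation inequality and the valuation property (\cite[\S5]{tconvex} and~\cite[\S9]{DS}), in the following form:

\begin{fact}
\label{valuation}
Suppose $\cR\preccurlyeq F\preccurlyeq F'$ and $F'$ is the definable closure of $F\cup\{y\}$. Then the value groups are $K$-vector spaces, and either $v(F'^{\times})=v(F^\times)$, or $v(F'^{\times})=v(F^\times)\oplus Kv(y-c)$ for some $c\in F$.
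\end{fact}

\noindent
Two positive infinitesimals are in the same \textbf{class} if each exceeds some power of the other. Thus the classes of a field correspond to the nonzero archimedean classes of its value group. By Fact~\ref{valuation}, $\langle x\rangle$ has finitely many classes. If $x\notin\R^n$, then it has a \textbf{lowest class}: the powers of any member of this class are coinitial in $\langle x\rangle^{>0}$.

\section{Approximate Solutions}
\label{approximate}

\noindent
A \textbf{system} consists of $f,G,V,B$ as in Section~\ref{introduction}, together with a compact definable set $Q\subseteq V\cap(B\times\R^q)$ containing the graph $\Lambda$ of $f|_B$. Such a $Q$ always exists. We allow $q=0$, in which case $\Lambda$ is just a box. Finite products of systems are systems.

\medskip\noindent
\emph{In this section and the next we fix a system.} Put $n:=p+q$. For $x=(u,y)$ near $Q$ and $\xi=(\xi_u,\xi_y)\in\R^p\times\R^q$, put
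\[
h(x):=y-f(u),\qquad \theta_x\xi:=\xi_y-G(x)\xi_u.
\]
Then $\Lambda=\{x\in Q:h(x)=0\}$ and $h$ is Lipschitz on $Q$. The map $\theta$ is definable, though $h$ need not be. Since $G$ is Lipschitz on compact sets,
\begin{equation}
\label{contact}
|dh_x-\theta_x|\leq C|h(x)|\qquad(x\in Q).
\end{equation}
Differentiating the equation for $f$ gives definable maps $G_\alpha$ with $\partial^\alpha f(u)=G_\alpha(u,f(u))$. For $a=(u_a,y_a)\in Q$ put $h_N(a,x):=y-\sum_{|\alpha|\leq N}G_\alpha(a)(u-u_a)^\alpha/\alpha!$. This is a definable map, and Taylor's theorem gives constants $C_N$ with
\begin{equation}
\label{taylor}
|h(x)-h_N(a,x)|\leq C_N|x-a|^{N+1}\qquad(a\in\Lambda,\ x\in Q).
\end{equation}
\emph{All points in this section are real.}

\subsection{Adapted Cells}
For a cell $X\subseteq Q$ and $x\in X$, put $D_x:=T_xX\cap\ker\theta_x$. For $I\subseteq\{1,\dots,q\}$, let $h_I$ and $\theta_{x,I}$ consist of the components of $h$ and $\theta_x$ indexed by $I$.

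\begin{definition}
A cell $X\subseteq Q$ is \textbf{adapted} if $\dim D_x$ has a constant value $e(X)$ on $X$, and there are a coordinate projection $\pi:\R^n\to\R^{e(X)}$, a set $I$ of size $\dim X-e(X)$, and a constant $C$ such that for all $x\in X$:
\begin{itemize}
\item[(A1)] $|\xi|\leq C|\pi\xi|$ for $\xi\in D_x$;
\item[(A2)] $|\theta_x\xi|\leq C|\theta_{x,I}\xi|$ for $\xi\in T_xX$.
\end{itemize}
\end{definition}

\begin{lemma}
\label{partition}
Every definable $S\subseteq Q$ is a finite disjoint union of adapted cells. Given finitely many linear maps on $\R^n$, we can arrange that their ranks on $D_x$ are constant on each cell.
\end{lemma}
\begin{proof}
Use induction on $\dim S$; we may assume that $S$ is a cell. Every linear subspace $L\subseteq\R^m$ has a coordinate projection $\pi$ onto $\R^{\dim L}$ with $|\xi|\leq C|\pi\xi|$ on $L$, where $C$ depends only on $m$: take a largest maximal minor of a basis matrix and use Cramer's rule. Apply this to $D_x$ and to $\theta_x(T_xS)$. Partition $S$ into cells on which $\dim D_x$, the two chosen projections and the given ranks are constant. The cells of dimension $\dim S$ are open in $S$, hence are as required. The inductive hypothesis applies to the others.
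\end{proof}

\noindent
On an adapted cell, Newton's method solves the equations $h_I=0$. Part (2) of the next lemma gives control over the remaining equations.

\begin{lemma}
\label{newton}
Let $X$ be an adapted cell and $\varphi:=\varphi_X$. There are $l\in\N$, a constant $C$, and a $C^1$ map
\[
\nu:X^\flat\to X,\qquad X^\flat:=\{x\in X:|h(x)|<\varphi(x)^l\},
\]
such that for all $x\in X^\flat$ and $\xi\in T_xX$:
\begin{enumerate}
\item $|\nu(x)-x|\leq\varphi(x)^{-l}|h_I(x)|$;
\item $|d(h\circ\nu)_x\xi|\leq C\,|h(\nu(x))|\,|\xi|$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $X$ is a point, let $\nu$ be the identity. Assume $m:=\dim X>0$. By (A1) and (A2), $A_x:=(\pi,\theta_{x,I}):T_xX\to\R^m$ is an isomorphism. Let $\sigma:\Omega\to X$ be a definable $C^2$ diffeomorphism with $\Omega\subseteq\R^m$ open and bounded, and put $H:=(\pi,h_I)\circ\sigma$. For $x=\sigma(z)$, put $L_x:=A_x\circ d\sigma_z$, and let $B_x$ be the closed ball about $z$ of radius $\frac12\dist(z,\R^m\setminus\Omega)$. The first two derivatives of $h$ are bounded on $Q$. So Fact~\ref{loj} and (\ref{contact}) give $l_0\geq1$ such that for all $x\in X$, with $\lambda:=\varphi(x)^{-l_0}\geq2$:
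\begin{itemize}
\item $B_x$ has radius at least $1/\lambda$, and $\sigma$ and $dH$ are $\lambda$-Lipschitz on $B_x$;
\item $|L_x^{-1}|\leq\lambda/2$ and $|dH_z-L_x|\leq\lambda|h(x)|$.
\end{itemize}
Suppose $|h(x)|<\lambda^{-4}$. On the ball $|w-z|\leq\lambda^{-3}$, the map
\[
w\mapsto w-L_x^{-1}\big(H(w)-(\pi x,0)\big)
\]
has derivative of norm at most $\frac{\lambda}{2}(\lambda^{-3}+\lambda^{-2})<\frac12$, and it moves $z$ by at most $\frac\lambda2|h_I(x)|$. It therefore has a unique fixed point $w$ in this ball, and $|w-z|\leq\lambda|h_I(x)|<\lambda^{-3}$. Put $\nu(x):=\sigma(w)$. Then
\[
\pi\nu(x)=\pi x,\qquad h_I(\nu(x))=0,\qquad|\nu(x)-x|\leq\lambda^2|h_I(x)|.
\]
As $dH_w$ is invertible, uniqueness and the inverse function theorem show that $\nu$ is $C^1$. This gives (1) for any $l\geq4l_0$.

For (2), put $x':=\nu(x)$ and $\eta:=d\nu_x\xi$. Then $\pi\eta=\pi\xi$ and $(dh_I)_{x'}\eta=0$, so (\ref{contact}) gives
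\begin{equation}
\label{small}
|\theta_{x',I}\eta|\leq C|h(x')||\eta|.
\end{equation}
Write $\eta=\eta_0+\eta_1$ with $A_{x'}\eta_0=(\pi\xi,0)$ and $A_{x'}\eta_1=(0,\theta_{x',I}\eta)$. By (A2) we have $\eta_0\in D_{x'}$, so $|\eta_0|\leq C|\xi|$ by (A1). Also $|\eta_1|\leq C|A_{x'}^{-1}||h(x')||\eta|$. Here $|h(x')|\leq C\lambda^2|h(x)|$. Moreover $\varphi(x')\geq\varphi(x)/2$, so by Fact~\ref{loj}, $|A_{x'}^{-1}|$ is at most a fixed power of $1/\varphi(x)$. Thus for large enough $l$ we have $|\eta_1|\leq|\eta|/2$ throughout $X^\flat$, and hence $|\eta|\leq C|\xi|$. Now (\ref{contact}), (A2) and (\ref{small}) give
\[
|dh_{x'}\eta|\leq|\theta_{x'}\eta|+C|h(x')||\eta|\leq C|h(x')||\xi|.\qedhere
\]
\end{proof}

\noindent
By (2) and Gronwall's inequality, if $x_0,x_1$ are joined by a piecewise $C^1$ path in $X^\flat$ of length at most $\ell$, then
\begin{equation}
\label{gronwall}
|h(\nu(x_1))|\leq \exp(C\ell)\,|h(\nu(x_0))|.
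\end{equation}

\begin{cor}
\label{leaf}
If $X$ is adapted and meets $\Lambda$, then $X\cap\Lambda$ is a $C^2$ manifold of dimension $e(X)$ with tangent spaces $D_x$. We call such a set $X\cap\Lambda$ a \textbf{leaf}.
\end{cor}
\begin{proof}
At $x\in X\cap\Lambda$ we have $dh_x=\theta_x$, so $h_I|_X$ is a submersion at $x$ whose differential has kernel $D_x$. A small connected neighborhood of $x$ in $X\cap h_I^{-1}(0)$ is therefore a manifold of dimension $e(X)$ inside $X^\flat$. On it $\nu$ is the identity by Lemma~\ref{newton}(1), so $h$ vanishes on it by (\ref{gronwall}).
\end{proof}

\subsection{Approaching the Frontier}
\emph{In this subsection $X$ is an adapted cell of positive dimension, $\varphi,l,\nu$ are as in Lemma~\ref{newton}, and $k\geq1$ and $j\geq2$ are integers.} Put $N:=k(l+j)+1$ and fix $r_0\in(0,1/2)$ with $C_Nr_0\leq1$. For $a\in\fr X$ put
\[
Y_a:=\big\{x\in X:\ |x-a|<r_0,\ \ |x-a|^k\leq\varphi(x),\ \ |h_N(a,x)|\leq|x-a|^N\big\},
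\]
and let $Z(X,k,j):=\{a\in\fr X:a\in\cl Y_a\}$. The family $(Y_a)$ and the set $Z(X,k,j)$ are definable.

\begin{lemma}
\label{horn}
Let $a\in\Lambda\cap\fr X$. Then $Y_a\subseteq X^\flat$, and $|\nu(x)-x|\leq\varphi(x)^j$ on $Y_a$. If $Y\subseteq Y_a$ is definable and connected and $a\in\cl Y$, then $\nu(Y)\subseteq X\cap\Lambda$.
\end{lemma}
\begin{proof}
For $x\in Y_a$, (\ref{taylor}) gives $|h(x)|\leq2|x-a|^N\leq|x-a|^{N-1}\leq\varphi(x)^{l+j}$. This proves the first two claims. Given $x\in Y$, take a definable path $\gamma:(0,1]\to Y$ with $\gamma(1)=x$ and $\gamma(t)\to a$ as $t\to0$. Its coordinates are bounded and piecewise monotone, so it has finite length. As $t\to0$ we have $\nu(\gamma(t))\to a$, and hence $h(\nu(\gamma(t)))\to0$. Now (\ref{gronwall}) gives $h(\nu(x))=0$.
\end{proof}

\begin{lemma}
\label{drop}
$Z(X,k,j)$ is a finite union of adapted cells $X_1$, each of which is disjoint from $\Lambda$ or satisfies $e(X_1)<e(X)$.
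\end{lemma}
\begin{proof}
By definable choice, cell decomposition and Lemma~\ref{partition}, we can partition $Z(X,k,j)$ into adapted cells $X_1$, each carrying continuous definable maps $\tau:X_1\to\R^{>0}$ and $\gamma$ with
\[
\gamma(a,t)\in Y_a,\qquad|\gamma(a,t)-a|=t\qquad(a\in X_1,\ 0<t<\tau(a)).
\]
Suppose $X_1$ meets $\Lambda$. Put $e_1:=e(X_1)$, and let $\pi_1$ be the projection in (A1) for $X_1$. By Corollary~\ref{leaf}, $\pi_1$ has a continuous section $s:P\to X_1\cap\Lambda$ over some cube $P=w_0+[-\rho,\rho]^{e_1}$ with $\rho>0$. Choose $0<t_1<t_2$ with $t_2<\rho/4$, $t_2<\min_P\tau\circ s$ and $2t_1<t_2^k/2$. By Lemma~\ref{horn},
\[
\Phi(w,t):=\nu\big(\gamma(s(w),t)\big)
\]
defines a continuous map $P\times[t_1,t_2]\to X\cap\Lambda$. At $x=\gamma(s(w),t)$ we have $t^k\leq\varphi(x)\leq t$ and $|\nu(x)-x|\leq\varphi(x)/2$. Therefore
\[
|\pi_1\Phi(w,t)-w|\leq2t<\rho/2,\qquad t^k/2\leq\varphi(\Phi(w,t))\leq2t.
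\]
By the Poincar\'e--Miranda theorem, the image of $(\pi_1,\varphi)\circ\Phi$ contains the box
\[
\big(w_0+[-\rho/2,\rho/2]^{e_1}\big)\times[2t_1,t_2^k/2].
\]
Since $(\pi_1,\varphi)$ is Lipschitz, $e(X)=\dim(X\cap\Lambda)\geq e_1+1$.
\end{proof}

\section{Finitely Generated Extensions}
\label{extensions}

\noindent
\emph{In this section points have coordinates in $\M$.} For $x\in Q$, let $e(x)$ be the least value of $e(X)$ over all adapted cells $X$ containing $x$. It depends only on the type of $x$. If $x\in\Lambda$, then $x$ lies on a leaf of dimension $e(x)$.

\begin{observation}
\label{generic}
Let $X$ be an adapted cell containing $x$ with $\dim X=\rk x$, and let $S$ be a definable set containing $x$. The set $\fr(X\setminus S)$ is empty or has dimension less than $\rk x$, so $x\notin\cl(X\setminus S)$. Hence there is $\delta\in\langle x\rangle^{>0}$ such that all points of $X$ within distance $\delta$ of $x$ lie in $S$. If $S$ is an adapted cell, this gives $T_xX\subseteq T_xS$. Thus $e(x)=e(X)$.
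\end{observation}

\noindent
The induction below passes through points that need not lie on $\Lambda$. Call $x\in Q$ a \textbf{formal point} if $|h(x)|<\langle x\rangle^{>0}$. Points of $\Lambda$ are formal, and real formal points lie on $\Lambda$.

\begin{thm}
\label{step}
Let $x\notin\R^n$ be a formal point, let $\epsilon$ be in the lowest class of $\langle x\rangle$, and let $S$ be a definable set containing $x$.
\begin{enumerate}
\item There is $x'\in\Lambda$ of the same type as $x$ such that $|x'-x|\leq c|h(x)|$ for some $c\in\langle x\rangle^{>0}$.
\item There are an adapted cell $X$ with $x\in X\subseteq S$, an integer $k\geq1$, and a point $a\in\Lambda$ such that
\[
|x-a|^k\leq\epsilon,\qquad e(a)<e(x),\qquad a\in Z(X,k,j)\ \text{ for all }j\geq2.
\]
\end{enumerate}
\end{thm}
\begin{proof}
We use induction on $\rk x$. Put
\[
\fm:=\{z\in\M:|z|^k\leq\epsilon\text{ for some integer }k\geq1\}.
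\]
This is a convex additive group of infinitesimals, closed under taking roots of positive elements. If $z\in\fm$ and $w\notin\fm$, then $|w|>|z|^{1/2}$, so $z/w\in\fm$.

Choose an adapted cell $X$ with $x\in X\subseteq S$ and $\dim X=\rk x$, such that $\epsilon=g(x)$ for a positive continuous definable function $g$ on $X$. Put $\varphi:=\varphi_X$. Fact~\ref{loj} applied to $1/g$ gives $\varphi(x)\in\fm$; in particular $\varphi(x)=\dist(x,\fr X)$. Among the points $b\in\cl X$ with $|x-b|\in\fm$, call those of least rank \emph{minimal}. Some point of $\fr X$ competes, so minimal points have rank less than $\rk x$.

We claim that $\langle b\rangle\cap\fm=\{0\}$ for every minimal $b$. Otherwise there are a cell $X_1\subseteq\cl X$ containing $b$ with $\dim X_1=\rk b$, and a positive continuous definable function $g_1$ on $X_1$ with $g_1(b)\in\fm$. By Fact~\ref{loj}, $\varphi_{X_1}(b)\in\fm$. Then some $b_1\in\fr X_1\subseteq\cl X$ has $|b-b_1|\in\fm$. As $\rk b_1<\rk b$, this contradicts minimality.

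Take a minimal $b$. Since $h$ is Lipschitz on $Q$, we have $|h(b)|\in\fm$, so $b$ is formal by the claim. If $b$ is real, put $a:=b\in\Lambda$. Otherwise the inductive hypothesis gives $a\in\Lambda$ of the same type as $b$ with $|a-b|\leq c|h(b)|$, where $c\in\langle b\rangle^{>0}$. As $1/c\notin\fm$, we get $|a-b|\in\fm$. In both cases $a$ is minimal, so $\langle a\rangle\cap\fm=\{0\}$. The element $\dist(a,\fr X)$ lies in this intersection and $\fr X$ is closed, so $a\in\fr X$.

Choose $k$ with $|x-a|^k\leq\min(\epsilon,\varphi(x))$. Let $j\geq2$, and let $N$ and $(Y_a)$ be associated with $X,k,j$. Since $x$ is formal, $|h(x)|<\varphi(x)^{N+1}\leq|x-a|^{N+1}$. As $|x-a|$ is infinitesimal, (\ref{taylor}) gives $|h_N(a,x)|\leq|x-a|^N$. Thus $x\in Y_a$.

Decompose the definable set $\{(a',x'):a'\in\fr X,\ x'\in Y_{a'}\}$ into cells, and let $W$ be the cell containing $(a,x)$. The distance from $a$ to the fiber $W_a$ lies in $\langle a\rangle\cap\fm$, so $a\in\cl W_a$. In particular $a\in Z(X,k,j)$. Lemma~\ref{drop} and Observation~\ref{generic} now give $e(a)<e(X)=e(x)$. This proves (2).

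The real fibers of $W$ are connected. So Lemma~\ref{horn}, transferred to $\M$, gives $x':=\nu(x)\in X\cap\Lambda$. We have $|x'-x|\leq\varphi(x)^{-l}|h(x)|<\langle x\rangle^{>0}$, so $x'$ has the same type as $x$ by Observation~\ref{generic}. This proves (1).
\end{proof}

\noindent
Iterating (2) connects each $x\in\Lambda$ to a real point by a chain in $\Lambda$ of at most $e(x)$ steps. Following such a chain part of the way gives:

\begin{cor}
\label{frontier}
If $M$ is a leaf, then every $a\in\fr M$ lies on a leaf of dimension less than $\dim M$.
\end{cor}
\begin{proof}
Note that $a\in\Lambda$. Put $\fn:=\{z\in\M:|z|<\langle a\rangle^{>0}\}$, a convex additive group closed under taking roots of positive elements. We show by induction on $e(x)$ that if $x\in\Lambda$, $|x-a|\in\fn$, and $x$ and $a$ have different types, then $e(a)<e(x)$.

A closed definable set containing $x$ also contains $a$, because its distance to $a$ lies in $\langle a\rangle\cap\fn=\{0\}$. Definable sets are boolean combinations of closed ones, so some closed definable set contains $a$ but not $x$. Its distance to $x$ is a positive element of $\langle x\rangle\cap\fn$. Hence $x$ is not real, and the lowest class of $\langle x\rangle$ lies in $\fn$. Theorem~\ref{step} gives $x_1\in\Lambda$ with $|x_1-a|\in\fn$ and $e(x_1)<e(x)$. Either $x_1$ has the type of $a$, or the inductive hypothesis applies to it. In both cases $e(a)\leq e(x_1)<e(x)$.

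Now write $M=X\cap\Lambda$ with $X$ adapted. Saturation gives $x\in M$ with $|x-a|\in\fn$. Since $a\notin X$, we get $e(a)<e(x)\leq\dim M$.
\end{proof}

\section{Examples}
\label{examples}

\noindent
\emph{In this section $\cR$ is the real field and $\epsilon$ is a positive infinitesimal.}

\subsection{Example 1}
Let $f=\exp$ on $[0,1]$, with $Q=[0,1]\times[0,3]$. Take $\delta>0$ below all powers of $\epsilon$, and put $x:=(\epsilon,\exp(\epsilon)+\delta)$. Since $\exp$ is transcendental, the value at $x$ of a nonzero real polynomial has the valuation of a power of $\epsilon$. So $\langle x\rangle$ has a single class, and $x$ is a formal point outside $\Lambda$. In Theorem~\ref{step} one can take $x'=(\epsilon,\exp\epsilon)$ and $a=(0,1)$. In particular, the type of a point does not decide whether it lies on $\Lambda$.

\subsection{Example 2}
The smooth function $f(u)=\exp(-1/u^2)$ satisfies the singular equation $u^3f'=2f$. Its Taylor polynomials depend definably on the point $(u,f(u))$, so (\ref{taylor}) holds, but (\ref{contact}) fails near $u=0$. The point $(\epsilon,f(\epsilon))$ lies on a curve and generates two classes. Lemma~\ref{classes} below shows that this cannot happen for a Noetherian map.

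\section{Counting Classes}
\label{counting}

\noindent
The aim of this section is the following consequence of Theorem~\ref{step}. It replaces Khovanskii's finiteness theorem, which is not available for our systems.

\begin{cor}
\label{uniform}
Let $M$ be a leaf and $\Pi$ a coordinate projection such that $\Pi|_M$ is an immersion. Then the fibers of $\Pi|_M$ are finite and of bounded size.
\end{cor}

\noindent
A \textbf{basic set} is a set $S\cap\Lambda$, where $S$ is definable and $\Lambda$ comes from some system. By Lemma~\ref{partition} it is a finite union of leaves.

\begin{lemma}
\label{classes}
If $x\in\M^n$ lies in a basic set of dimension at most $d\in\N$, then $\langle x\rangle$ has at most $d$ classes.
\end{lemma}
\begin{proof}
We use induction on $d$, for all systems at once. Let $x\in S\cap\Lambda$ with $\dim(S\cap\Lambda)\leq d$, and let $\delta_1>\dots>\delta_s$ represent the classes of $\langle x\rangle$, where we may assume $s\geq1$. Take a cell $X\subseteq S$ containing $x$ and a definable $C^1$ map $g:X\to[0,1]^s$ with $g(x)=(\delta_1,\dots,\delta_s)$. The graph of $g|_{X\cap\Lambda}$ has dimension at most $d$, and it is a basic set for the product of the given system with the box $[0,1]^s$. So we may assume that the $\delta_i$ are coordinates of $x$.

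We have $e(x)\leq d$. Theorem~\ref{step} gives $a\in\Lambda$ and $k$ with $e(a)<d$ and $|x-a|\leq\delta_s^{1/k}$. For $i<s$ we have $\delta_s^{1/k}<\delta_i/2$, so some coordinate of $a$ is in the class of $\delta_i$. Since $a$ lies on a leaf of dimension $e(a)$, the inductive hypothesis gives $s-1\leq e(a)\leq d-1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{uniform}]
Put $d:=\dim M$. For each $m\geq1$, the fiber product
\[
\{(x_1,\dots,x_m)\in M^m:\Pi x_1=\dots=\Pi x_m\}
\]
is a basic set. It has dimension at most $d$, since $M$ is a countable union of sets on which $\Pi$ is bi-Lipschitz.

Consider a fiber of $\Pi|_M$ in $\M$. Let $A$ be the set of coordinates of its points, and put $F:=\langle A\rangle$. By Lemma~\ref{classes}, applied to all the fiber products, $F$ has at most $d$ classes. By Hahn's embedding theorem its value group $\Gamma$ embeds in $\R^d$. The real closed field $F$ has residue field $\R$, so it embeds in the Hahn field $\R((t^\Gamma))$. Hence $|F|\leq2^{\fc}$.

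Thus every fiber in $\M$ has at most $2^{\fc}$ points. By saturation every such fiber is finite, and by saturation again their sizes are bounded.
\end{proof}

\section{Polynomial Boundedness}
\label{polybdd}

\noindent
We can now prove the main result.

\begin{thm}
\label{main}
Let $\cR$ be a polynomially bounded o-minimal expansion of the real field with field of exponents $K$, and let $\cF$ be any family of restricted Noetherian maps over $\cR$. Then:
\begin{enumerate}
\item $(\cR,\cF)$ is o-minimal;
\item $(\cR,\cF)$ is model complete in the language with predicates for the definable sets of $\cR$ and for the graphs of the members of $\cF$;
\item $(\cR,\cF)$ is polynomially bounded with field of exponents $K$.
\end{enumerate}
\end{thm}

\noindent
\emph{In this section, basic sets and leaves come from finite products of boxes and of systems for members of $\cF$.} A \textbf{projected set} is the image of a basic set under a coordinate projection. Projected sets are bounded, and existentially definable in the language of (2). They include all bounded definable sets and the graphs of the members of $\cF$. By taking products of systems, one sees that they are closed under finite unions, intersections and products, and under images by definable maps with bounded graph.

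\subsection{Fibers of Projected Sets}
The first lemma is the usual fiber cutting argument; compare~\cite{gabrielov,pfaffian}.

\begin{lemma}
\label{cutting}
Every projected set $E\subseteq\R^m$ is a finite union of sets $\Pi(M)$, where $M$ is a leaf, $\Pi$ is a coordinate projection, and $\Pi|_M$ is an immersion. Given a coordinate projection $\Pi_0$ on $\R^m$, we can arrange that $\Pi_0\circ\Pi$ has constant rank on each $M$.
\end{lemma}
\begin{proof}
Write $E=\Pi(S\cap\Lambda)$ with $S\subseteq Q$, and use induction on $\dim S$. By Lemma~\ref{partition} we may assume that $S=X$ is an adapted cell meeting $\Lambda$, and that $\Pi$ and $\Pi_0\circ\Pi$ have constant rank on the spaces $D_x$. If $\Delta_x:=D_x\cap\ker\Pi$ is zero, we are done.

Otherwise put $s:=\dim X$, take a definable $C^2$ diffeomorphism $\iota:X\to\R^s$, and for $c\in\R^s$ put
\[
X_c:=\{x\in X:\ \iota(x)-c\text{ is orthogonal to }d\iota_x(\Delta_x)\}.
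\]
For each $x$, the points $c$ with $x\in X_c$ form a proper affine subspace. So $\{(x,c):x\in X_c\}$ has dimension less than $2s$, and we can fix $c$ with $\dim X_c<s$. A nonempty fiber of $\Pi|_{X\cap\Lambda}$ is closed in $X$, and it is a manifold with tangent spaces $\Delta_x$. The function $|\iota-c|^2$ attains a minimum on it, necessarily at a point of $X_c$. Thus $E=\Pi(X_c\cap\Lambda)$, and the inductive hypothesis applies.
\end{proof}

\begin{lemma}
\label{boundary}
For every projected set $E\subseteq\R^{m+1}$ there is a projected set $E'\subseteq\R^{m+1}$ whose fibers $E'_a$, $a\in\R^m$, are finite and of bounded size, and such that $E'_a$ contains the boundary of $E_a$ in $\R$.
\end{lemma}
\begin{proof}
Let $(a,c)\in\M^m\times\M$ be such that $c$ is a boundary point of $E_a$. By saturation, it suffices to find a projected set that contains $(a,c)$ and has finite fibers of bounded size.

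Let $A$ be a projected set containing $a$ of least possible dimension $d$. We may replace $E$ by $E\cap(A\times\R)$. Apply Lemma~\ref{cutting}, with $\Pi_0$ the projection to $\R^m$. Then $c$ is a boundary point of $\Pi(M)_a$ for one of the resulting leaves $M$. We have $a\in\Pi_0\Pi(M)\subseteq A$, so $\Pi_0\Pi$ has rank $d$ on $M$, and $\dim M\leq d+1$. Since $M$ is bounded, $(a,c)=\Pi x$ for some $x\in\cl M$.

If $\dim M=d+1$, then the fibers of $\Pi_0\Pi|_M$ are curves on which the last coordinate of $\Pi$ is a local diffeomorphism. In that case $\Pi(M)_a$ is open, so $x\in\fr M$, and Corollary~\ref{frontier} puts $x$ on a leaf of dimension at most $d$. If $\dim M=d$, then $x$ lies on such a leaf as well, whether $x\in M$ or $x\in\fr M$.

So $(a,c)$ lies in a projected set of dimension at most $d$. Applying Lemma~\ref{cutting} to this set gives $(a,c)\in\Pi'(M')$, where $M'$ is a leaf of dimension at most $d$ on which $\Pi_0\Pi'$ has constant rank. By the choice of $d$ this rank is at least $d$, so $\Pi_0\Pi'|_{M'}$ is an immersion. By Corollary~\ref{uniform}, $\Pi'(M')$ is as required.
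\end{proof}

\subsection{Complements and Growth}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $J:=[-1,1]$. We first show by induction on $m$ that the complement in $J^m$ of a projected set is projected. The case $m=0$ is trivial. Let $E\subseteq J^{m+1}$ be projected, and take $E'$ as in Lemma~\ref{boundary}, with $J^m\times\{-1,1\}\subseteq E'\subseteq J^{m+1}$. For each $s$, the set of $a$ such that $E'_a$ has at least $s$ points is projected. By induction, so is the set $A_s$ of $a$ such that $E'_a$ has exactly $s$ points $c_1(a)<\dots<c_s(a)$. The graphs of the functions $c_i$ on $A_s$, and the open bands between consecutive graphs, are then projected. These finitely many pieces $P$ partition $J^{m+1}$. Each fiber $P_a$ is contained in $E_a$ or disjoint from it. Thus $P\setminus E$ is the part of $P$ over the complement of the projection of $P\cap E$, and it is projected by the inductive hypothesis. This completes the induction.

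Fix a semialgebraic homeomorphism $\R\to(-1,1)$ and apply it coordinatewise. The subsets of the spaces $\R^m$ whose images are projected are closed under boolean operations, products and projections. They include all definable sets and the graphs of the members of $\cF$, and they are existentially definable. So they are exactly the sets definable in $(\cR,\cF)$. This proves (2), and the case $m=0$ of Lemma~\ref{boundary} proves (1).

For (3), let $g:(0,t_0)\to(0,1)$ be definable in $(\cR,\cF)$, where $t_0\in\R^{>0}$. By o-minimality it suffices to show that $g(t)\sim ct^r$ as $t\to0^+$, for some $c>0$ and $r\in K$. The graph of $g$ is a projected set of dimension $1$. Take a positive infinitesimal $t^*\in\M$. By Lemma~\ref{cutting} we have $(t^*,g(t^*))=\Pi x$, where $x$ lies on a leaf $S\cap\Lambda$ of dimension at most $1$ that $\Pi=(\Pi_1,\Pi_2)$ maps into the graph of $g$. Apply Theorem~\ref{step}(2) to $x$ and $S\cap\{\Pi_1>0,\ \Pi_2>0\}$ to get $X,k,a$. Then $e(a)=0$, so $a$ is real by Lemma~\ref{classes}. Since $|x-a|$ is infinitesimal, $\Pi_1a=0$.

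By Fact~\ref{loj}, choose $j\geq2$ with $\varphi_X^{j-1}\leq\min(\Pi_1,\Pi_2)$ on $X$. As $a\in Z(X,k,j)$, there is a continuous definable curve $\gamma:(0,1]\to Y_a$ with $\gamma(s)\to a$ as $s\to0$. By Lemma~\ref{horn}, the continuous curve $\beta:=\nu\circ\gamma$ lies in $X\cap\Lambda$, and $|\beta-\gamma|\leq(\varphi_X\circ\gamma)^j$. Since $\varphi_X(\gamma(s))\to0$ and $\gamma$ is definable in $\cR$,
\[
\Pi_i\beta(s)\sim\Pi_i\gamma(s)\sim c_is^{r_i}\qquad(i=1,2),
\]
with $c_i>0$, $r_i\in K$ and $r_1>0$. Now $\Pi_2\beta=g\circ\Pi_1\beta$, and $\Pi_1\beta$ is positive and continuous with limit $0$ at $0$. Hence $g(t)\sim c_2(t/c_1)^{r_2/r_1}$.
\end{proof}

\section{Other Results}
\label{other}

\subsection{The Unrestricted Exponential}
Wilkie~\cite{wilkie} proved that the real exponential field is model complete. This now holds over every polynomially bounded base.

\begin{cor}
$(\cR,\exp)$ is model complete in the language with a symbol for $\exp$ and predicates for the definable sets of $\cR$.
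\end{cor}
\begin{proof}
By~\cite[Theorem B]{DS}, if $\cR'$ is a polynomially bounded o-minimal expansion of the real field that defines $\exp|_{[0,1]}$, then $(\cR',\exp,\log)$ has quantifier elimination in the language with symbols for $\exp$, $\log$ and all functions definable in $\cR'$. By Theorem~\ref{main} this applies to $\cR':=(\cR,\exp|_{[0,1]})$, and the graphs of all these functions are existentially definable in $(\cR,\exp)$.
\end{proof}

\subsection{Power Functions}
For structures that define the restricted power functions, the next result is due to Miller; see~\cite{powers,linear}. Theorem~\ref{main} removes that hypothesis. We include the rest of the argument, which follows the method of~\cite{DMM,powers}.

\begin{cor}
Let $K'$ be a field with $K\subseteq K'\subseteq\R$. Then $(\cR,(x^r)_{r\in K'})$ is o-minimal and polynomially bounded, with field of exponents $K'$.
\end{cor}
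\begin{proof}
By Theorem~\ref{main} we may assume that $\cR$ defines $\exp|_{[0,1]}$. Use the language with symbols for all functions definable in $\cR$ and for the new powers. Let $F$ be a substructure of a model of the theory of the expansion, so that $\Gamma:=v(F^\times)$ is an ordered $K'$-vector space, and let $y$ be an element of the model outside $F$. We claim that the cut of $y$ in $F$ determines, up to isomorphism over $F$, the substructure generated by $F$ and $y$. Note that if $u>0$ and $v(u)=0$, then $u^r$ is the value at $u$ of a function definable in $\cR$. Write $F\langle y\rangle$ for the closure of $F\cup\{y\}$ under such functions.

If $F\langle y\rangle$ has value group $\Gamma$, then its positive elements have the form $zu$ with $z\in F^{>0}$ and $v(u)=0$. So it is closed under the new powers, and their values are determined. Otherwise, by Fact~\ref{valuation}, we may replace $y$ by some $|y-c|$ and assume that $y>0$ and $v(y)\notin\Gamma$. Adjoin the elements $y^{r}$ one at a time, with $r$ running through a well-ordered $K$-basis of $K'$. Each has a new value, so its cut over the preceding field is determined by the ordering of $\Gamma\oplus K'v(y)$, and hence by the cut of $y$. By Fact~\ref{valuation} the resulting field has value group $\Gamma\oplus K'v(y)$. Its positive elements have the form $zy^ru$ with $r\in K'$ and $z,u$ as before, and the claim follows.

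A back-and-forth argument now shows that the type of $y$ over $F$ is determined by its cut. So the expansion is o-minimal and all substructures are definably closed. For $F=\R$ and $y>\R$, the generated substructure has value group $K'v(y)$. This gives polynomial boundedness and the field of exponents.
\end{proof}

\subsection{Logarithmic Spirals}
For real $\omega\neq0$, put $S_\omega:=\{(e^t\cos\omega t,\,e^t\sin\omega t):t\in\R\}$. Expansions by such curves are studied in~\cite{linear}, for structures that define arcs of $\exp$ and $\sin$. The following dichotomy needs no such assumption.

\begin{cor}
Let $\mathcal S$ be any o-minimal expansion of the real field. If $\mathcal S$ defines no irrational power function, then $(\mathcal S,S_\omega)$ is d-minimal and has NIP. Otherwise $(\mathcal S,S_\omega)$ defines $\Z$.
\end{cor}
\begin{proof}
Put $\alpha:=\exp(2\pi/|\omega|)$. In the first case $\mathcal S$ is polynomially bounded with field of exponents $\Q$, by~\cite{dichotomy}. By Theorem~\ref{main}, so is its o-minimal expansion $\mathcal S'$ by the restrictions of $\exp$, $\sin$ and $\cos$ to $[0,1]$. For every such structure, $(\mathcal S',\alpha^{\Z})$ is d-minimal~\cite[\S3.4]{dminimal} and has NIP~\cite{GH}, and here it defines $S_\omega$. In the second case $(\mathcal S,S_\omega)$ defines both $\alpha^{\Z}$ and $\alpha^{r\Z}$ for some irrational $r$, and these two groups define $\Z$ over the real field~\cite{hieronymi}.
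\end{proof}

\section{Conclusion}
\label{conclusion}

\noindent
Our method leaves the following questions unanswered.
\begin{enumerate}
\item Does Theorem~\ref{main} hold when $G$ is only $C^1$? The estimate (\ref{contact}) survives, but we have no substitute for (\ref{taylor}).
\item Does every o-minimal expansion of the real field, polynomially bounded or not, remain o-minimal after adjoining all classical restricted Noetherian functions?
\item Does every power bounded o-minimal field have an elementary extension with a power bounded o-minimal expansion by a restricted exponential function?
\item Can the bound in Corollary~\ref{uniform} be made effective when $\cR$ has effective cell decomposition?
\end{enumerate}

\begin{thebibliography}{DMM94}

\bibitem[BG26]{BG}
A.~Berarducci and F.~Gallinaro, \emph{On the elementary theory of the real exponential field}, arXiv:2603.08365 (2026).

\bibitem[BCN26]{BCN}
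G.~Binyamini, O.~Carmon, and D.~Novikov, \emph{Logarithmic--exponential preparation in sharply o-minimal structures}, arXiv:2609.20668 (2026).

\bibitem[Dri97]{tconvex}
L.~van den Dries, \emph{$T$-convexity and tame extensions II}, J. Symbolic Logic \textbf{62} (1997), 14--34.

\bibitem[Dri98]{tame}
L.~van den Dries, \emph{Tame topology and o-minimal structures}, London Math. Soc. Lecture Note Ser., vol.~248, Cambridge University Press, 1998.

\bibitem[DMM94]{DMM}
L.~van den Dries, A.~Macintyre, and D.~Marker, \emph{The elementary theory of restricted analytic fields with exponentiation}, Ann. of Math. \textbf{140} (1994), 183--205.

\bibitem[DM96]{DM}
L.~van den Dries and C.~Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. \textbf{84} (1996), 497--540.

\bibitem[DS00]{DS}
L.~van den Dries and P.~Speissegger, \emph{The field of reals with multisummable series and the exponential function}, Proc. London Math. Soc. \textbf{81} (2000), 513--565.

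\bibitem[Gab96]{gabrielov}
A.~Gabrielov, \emph{Complements of subanalytic sets and existential formulas for analytic functions}, Invent. Math. \textbf{125} (1996), 1--12.

\bibitem[Geh15]{gehret}
A.~Gehret, \emph{NIP for the asymptotic couple of the field of logarithmic transseries}, arXiv:1503.06496 (2015).

\bibitem[GH11]{GH}
A.~G\"unayd{\i}n and P.~Hieronymi, \emph{Dependent pairs}, J. Symbolic Logic \textbf{76} (2011), 377--390.

\bibitem[Hie10]{hieronymi}
P.~Hieronymi, \emph{Defining the set of integers in expansions of the real field by a closed discrete set}, Proc. Amer. Math. Soc. \textbf{138} (2010), 2163--2168.

\bibitem[Kap22]{kaplan}
E.~Kaplan, \emph{Liouville closed $H_T$-fields}, arXiv:2201.13258 (2022).

\bibitem[LeG10]{legal}
O.~Le Gal, \emph{A generic condition implying o-minimality for restricted $C^\infty$-functions}, Ann. Fac. Sci. Toulouse Math. \textbf{19} (2010), 479--492.

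\bibitem[LMS03]{LMS}
J.-M.~Lion, C.~Miller, and P.~Speissegger, \emph{Differential equations over polynomially bounded o-minimal structures}, Proc. Amer. Math. Soc. \textbf{131} (2003), 175--183.

\bibitem[Mil94a]{dichotomy}
C.~Miller, \emph{Exponentiation is hard to avoid}, Proc. Amer. Math. Soc. \textbf{122} (1994), 257--259.

\bibitem[Mil94b]{powers}
C.~Miller, \emph{Expansions of the real field with power functions}, Ann. Pure Appl. Logic \textbf{68} (1994), 79--94.

\bibitem[Mil05]{dminimal}
C.~Miller, \emph{Tameness in expansions of the real field}, Logic Colloquium '01, Lect. Notes Log., vol.~20, Assoc. Symbol. Logic, 2005, pp.~281--316.

\bibitem[Mil11]{linear}
C.~Miller, \emph{Expansions of o-minimal structures on the real field by trajectories of linear vector fields}, Proc. Amer. Math. Soc. \textbf{139} (2011), 319--330.

\bibitem[Spe99]{pfaffian}
P.~Speissegger, \emph{The Pfaffian closure of an o-minimal structure}, J. Reine Angew. Math. \textbf{508} (1999), 189--211.

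\bibitem[Wil96]{wilkie}
A.~J. Wilkie, \emph{Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function}, J. Amer. Math. Soc. \textbf{9} (1996), 1051--1094.

\end{thebibliography}

\end{document}
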